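# Local Limit Theorem and Gaussian Fluctuations for Diffusive Random Walks in Random Environment

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider random walks in a uniformly elliptic i.i.d. random environment on $\mathbb Z^d$, $d\ge3$. We assume only that the exit law from a large ball is, with high probability, weakly close to that of a Brownian motion. This is known for small isotropic or reflection invariant perturbations of simple random walk. We prove a uniform quenched local limit theorem with the optimal error exponent: the relative error is $n^{-1/4+o(1)}$ for $d=3$ and $n^{-1/2+o(1)}$ for $d\ge4$. We then identify the fluctuations. They are driven by a single white noise, which vanishes only for balanced environments. In the isotropic case, the invariant measure of the walk fluctuates like a Gaussian free field. For $d=3$, the same noise gives the leading corrections to transition probabilities, exit laws and mean sojourn times.

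## 1 Introduction

### 1.1 The model

**General description.** Fix $d\ge3$. An environment $\omega=(\omega_x)_{x\in\mathbb Z^d}$ assigns to each site a probability vector $(\omega_x(e))_{|e|=1}$. Under $\mathbb P$ these vectors are i.i.d., and $\omega_x(e)\ge\kappa$ for a constant $\kappa>0$. The random walk in random environment (RWRE) is the Markov chain $X$ with kernel $p(x,x+e)=\omega_x(e)$. For fixed $\omega$ and starting point $x$, its law and expectation are $\mathbf P_x$ and $\mathbf E_x$. The local drift is $b=\sum_e e\,\omega_0(e)$, and $\mathbb P$ is *balanced* if $b=0$ almost surely.

**Additional requirements.** Let $\tau_L$ be the exit time from $V_L=\{x\in\mathbb Z^d:|x|\le L\}$, and let $d_W$ be the Wasserstein distance of order one. Our hypothesis is the following.

* **E.** There is a positive definite matrix $A_0$ such that for all $\eta,q>0$,
$$\mathbb P\big(d_W(\mathbf P_0(X_{\tau_L}/L\in\cdot),\varpi)>\eta\big)=O(L^{-q}).$$
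Here $\varpi$ is the exit law from the unit ball of Brownian motion with covariance $A_0$, started at $0$.

The accuracy $\eta$ is fixed, and nothing is assumed about time, symmetry or the strength of the disorder. In the perturbative regime, **E** follows from a known theorem.

**Theorem** ([BZ]; [B1, Theorem 2.1(ii)]; [BB]). *There is $\varepsilon_0(d)>0$ with the following property. Suppose that $|\omega_0(e)-1/(2d)|\le\varepsilon_0$ almost surely, and that the law of $\omega_0$ is invariant under reflections in the coordinate hyperplanes. Then there is a homogeneous symmetric nearest neighbor walk such that, for each $\eta>0$, some Markov kernel $\Sigma$ of bounded range satisfies*
$$\mathbb P\big(\|(\Pi_L-\pi_L)\Sigma\|_1>\eta\big)\le e^{-(\log L)^2}\quad\text{for all large }L.$$
*Here $\Pi_L$ and $\pi_L$ are the exit laws from $V_L$ of the RWRE and of the homogeneous walk, both started at $0$.*

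The first two references treat *isotropic* laws, which are invariant under all lattice isometries. The homogeneous walk is then simple random walk. Combined with Donsker's theorem, the estimate gives **E**. All results below are therefore unconditional for these environments.

### 1.2 Informal description of the results

**Transition probabilities.** Up to parity, $p^n(0,y)$ is uniformly approximated by $2\rho(y)g_n(y)$, where $g_n$ is a Gaussian density and $\rho$ is a stationary invariant measure. We find the exact exponent of the error (Theorem 2.1). Green's function asymptotics and a Harnack inequality follow (Corollary 2.1).

**Fluctuations.** On large scales the disorder acts as a white noise drift. We construct this noise, decide when it degenerates, and express the fluctuations of $\rho$ through it (Theorem 2.2). For $d=3$ we obtain the next term in the local limit theorem. It is random and Gaussian (Theorem 2.3).

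**Exit laws and mean sojourn times.** For $d=3$ we find the limit laws of their deviations from the Brownian values, and we bound these deviations in all dimensions (Theorem 2.4). In particular, we prove Assumption **A2** of Baur [B1] and the equality $D_1=D_2$ conjectured there.

### 1.3 Discussion of this work

Baur [B1] proposed deducing information on time from information on exit laws, and identified traps as the obstacle. We carry out this program down to the lattice scale. No invariant measure is known in advance, so energy methods are not available. We replace them by four arguments.

* A counting argument shows that traps are shallow under **E** (Lemma 3.1).
* The same lemma, with a coupling, turns weak convergence of exit laws into regularity of harmonic functions (Section 4).
* A weak deterministic smoothing in time is amplified across scales to a gradient bound for the heat kernel (Section 6).
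* A sharp Wasserstein estimate is converted, without loss, into pointwise asymptotics (Section 8).

Several tools are borrowed. The compactness iteration is due to Avellaneda and Lin [AL], and its use in random media to Armstrong and Smart [AS]. Doubling of variables follows Ishii and Lions [IL]. Combining Green's function bounds with a variance inequality follows Gloria and Otto [GO]. Our dyadic averaging is a form of the multiscale Poincaré inequality of [AKM]. The lexicographic martingale was used for conductances by Biskup, Salvi and Wolff [BSW]. For divergence form equations, it is known that one white noise governs all fluctuations [GM, AKM, DGO].

### 1.4 A brief history

Diffusive behavior at weak disorder in $d>2$ was predicted by Derrida and Luck [DL] and by Fisher [Fi]. Bricmont and Kupiainen [BK] proved it for isotropic walks, and Sznitman and Zeitouni [SZ] for isotropic diffusions. For the latter model, Fehrman constructed an invariant measure and obtained non-optimal polynomial rates [F1, F2]. The approach through exit laws was introduced by Bolthausen and Zeitouni [BZ] and developed in [B1, BB]. It led to an invariance principle for reflection invariant environments that are balanced in one direction [B2].

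Local limit theorems are known when additional structure is present: reversibility [BH], balance [DG], or ballisticity in $d\ge4$ [BCR]. The recent preprints on the directional zero-one law and the ballisticity conjecture [O1, O2] concern directional transience. To our knowledge, no local limit theorem, sharp rate or fluctuation theorem has been available in the regime of Bricmont and Kupiainen.

### 1.5 Open problems

We do not prove that **E** holds for isotropic environments at strong disorder. Our results reduce the finer questions about such walks to this one. We also do not treat $d=2$, and we do not remove the factor $n^{o(1)}$ from the uniform error bound.

## 2 Basic notation and main results

### 2.1 Basic notation

**Sets and functions.** Put $\langle x\rangle=1\vee|x|$ and $V_r(x)=x+V_r$. The outer boundary of $V$ is $\partial V$, and its exit time is $\tau_V$. The hitting and return times of $x$ are $T_x$ and $T_x^+$. On the lattice, $\nabla_eu(x)=u(x+e)-u(x)$ and $|\nabla u|=\max_e|\nabla_eu|$. Gradients of kernels act on the first variable.

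**Kernels.** Let $\mathcal L=p-I$. We call $u$ *harmonic* in $V$ if $\mathcal Lu=0$ on $V$. The semigroup $P_t=e^{t\mathcal L}$ has kernel $q_t(x,y)$, and the Green's function is $G=\sum_np^n=\int_0^\infty q_t\,dt$. In the proofs $X$ runs in continuous time. This changes neither exit laws nor mean exit times.

For the matrix $A$ of Theorem 2.1, $g_t$ is the centered Gaussian density with covariance $tA$, and $\bar P_t$ is convolution with $g_t$. Its generator is $\bar{\mathcal L}=\frac12\sum A_{ij}\partial_i\partial_j$, and $\bar G=\int_0^\infty g_t\,dt$. We write $\bar G_B$ for the Green's function of $\bar{\mathcal L}$ in the unit ball with pole at $0$, extended by zero.

**Constants and high probability.** We use an auxiliary large parameter $N$. Points, radii and times are bounded by $N^C$, with $C$ arbitrary but fixed. An event holds *with overwhelming probability* (w.o.p.) if it fails with probability $O(N^{-q})$ for every $q$, uniformly in these parameters. As in [EKY], we write $Y\prec Z$, or $Y=O_\prec(Z)$, if $|Y|\le N^\varepsilon Z$ w.o.p. for every $\varepsilon>0$. A term is *negligible* if it is $\prec N^{-q}$ for every $q$. Two rules are used throughout.

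1. By a union bound, such estimates hold simultaneously for all parameter values. Real times are handled by a grid of polynomially small mesh. If an estimate involves an arbitrary function, the exceptional event does not depend on that function, unless we call the function deterministic.
2. Suppose $Y$ does not depend on $N$, its parameters have size at most $n$, and $a$ is deterministic. Then $Y\prec a$ for all $N\ge n$ if and only if $\|Y\|_{L^q(\mathbb P)}\le C_{q,\varepsilon}n^\varepsilon a$ for all $q,\varepsilon$. Hence these bounds can be multiplied, averaged over $\mathbb P$, integrated and summed. This includes infinite sums and integrals that converge with a power to spare.

### 2.2 Main results on transition probabilities

Assume **E** from now on, and set
$$\beta=\tfrac14\ \text{ if }d=3,\qquad \beta=\tfrac12\ \text{ if }d\ge4.$$

**Theorem 2.1.** *There are a positive multiple $A$ of $A_0$ and a stationary field $\rho(y)=\rho(y,\omega)>0$ with the following properties.*

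(i) *$\mathbb E\rho(0)=1$ and $\sum_x\rho(x)p(x,y)=\rho(y)$. All positive and negative moments of $\rho(0)$ are finite.*

(ii) *Let $\mathcal E_n=\sup_y|p^n(0,y)-2\rho(y)g_n(y)|$, where $y$ runs over the sites with the parity of $n$. For all $\varepsilon,q>0$,*
$$\mathbb P\big(\mathcal E_n>n^{-d/2-\beta+\varepsilon}\big)=O(n^{-q}).$$

(iii) *Unless $\mathbb P$ is balanced, $n^{d/2+\beta}\mathcal E_n$ does not tend to zero in probability.*

**Corollary 2.1.** *The following statements hold almost surely.*

(i) *$G(0,y)=\rho(y)\bar G(y)\big(1+O(|y|^{-2\beta+\varepsilon})\big)$ as $y\to\infty$, for each $\varepsilon>0$.*

(ii) *For all large $L$, every $u\ge0$ harmonic in $V_L$ satisfies $\max_{V_{L/2}}u\le C\min_{V_{L/2}}u$, with $C$ deterministic. In particular, positive harmonic functions on $\mathbb Z^d$ are constant.*

### 2.3 Main results on fluctuations

Given a centered, stationary, uncorrelated $\mathbb R^d$-valued field $(\xi_z)$ and $a\in L^2(\mathbb R^d;\mathbb R^d)$, put
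$$\xi(a)=\sum_z\xi_z\cdot\int_{z+[0,1)^d}a,\qquad W_L(a)=L^{-d/2}\,\xi\big(a(\cdot/L)\big).$$
We write $Y\simeq Z$ if $Y-Z\to0$ in probability.

**Theorem 2.2.** *There is such a field $\xi_z=\xi_z(\omega)$, with covariance $Q=\mathbb E[\xi_0\otimes\xi_0]$, for which the following holds.*

(i) *The finite-dimensional laws of $W_L$ converge to those of the Gaussian white noise $W$ with $\operatorname{Var}W(a)=\int a\cdot Qa$.*

(ii) *$Qv=0$ if and only if $v\cdot b=0$ almost surely.*

(iii) *For $f\in C_c^\infty(\mathbb R^d)$,*
$$L^{-1-d/2}\sum_y(\rho(y)-1)f(y/L)\simeq W_L(\nabla\bar G*f).$$

*If $\mathbb P$ is isotropic and not balanced, the limit in (iii) is a nonzero multiple of the Gaussian free field.*

**Theorem 2.3** ($d=3$)**.** *Let $y_n$ have the parity of $n$, with $y_n/\sqrt n\to y$. Then*
$$n^{7/4}\Big(\frac{p^n(0,y_n)}{2\rho(y_n)}-g_n(y_n)\Big)\simeq W_{\sqrt n}(K_y),$$
*where*
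$$K_y(z)=\int_0^\infty\big(g_{1-\tau}(z)1_{\{\tau<1\}}-g_1(y)\big)\nabla g_\tau(z-y)\,d\tau.$$
*The Gaussian limit is nondegenerate unless $\mathbb P$ is balanced.*

### 2.4 Main results on exit laws and mean sojourn times

**Theorem 2.4.** *Let $f\in C^\infty(\mathbb R^d)$, and let $u$ solve $\bar{\mathcal L}u=0$ in the unit ball with boundary values $f$.*

(i) *With $N=L$, uniformly in $x\in V_L$,*
$$\mathbf E_xf(X_{\tau_L}/L)=u(x/L)+O_\prec(L^{-2\beta}),\qquad \mathbf E_x\tau_L=\frac{L^2-|x|^2}{\operatorname{tr}A}+O_\prec(L^{2-2\beta}).$$

(ii) *If $d=3$, then with $\mathrm{id}(z)=z$,*
$$L^{1/2}\big(\mathbf E_0f(X_{\tau_L}/L)-u(0)\big)\simeq W_L(\bar G_B\nabla u),$$
$$L^{-3/2}\big(\operatorname{tr}A\;\mathbf E_0\tau_L-L^2\big)\simeq-2W_L(\bar G_B\,\mathrm{id}).$$

**Remark 2.1.** Part (i) implies $\mathbb P(\mathbf E_0\tau_L>(\log L)^4L^2)\le L^{-8d}$ for large $L$, which is **A2** of [B1]. By Borel–Cantelli, the lower and upper limits $D_1,D_2$ of the normalized sojourn times in [B1] both equal $1/\operatorname{tr}A$.

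### 2.5 Perturbation at one site

Let $\omega^z$ be $\omega$ with $\omega_z$ replaced by an independent copy $\omega'_z$. Objects computed in $\omega^z$ carry a prime, and they obey the same estimates as unprimed ones. Put
$$D_zF=F(\omega)-F(\omega^z),\qquad \delta_zu=\sum_e(\omega_z(e)-\omega_z'(e))\nabla_eu(z).$$
Duhamel's formula reads
$$D_zP_tf(x)=\int_0^tq'_s(x,z)\,\delta_zP_{t-s}f\,ds.\tag{2.1}$$

Every $F\in L^2(\mathbb P)$ has an orthogonal (Hoeffding) expansion $F-\mathbb EF=\sum_SF_S$ over finite nonempty $S\subset\mathbb Z^d$. Here $F_S$ depends on $(\omega_z)_{z\in S}$ and is centered in each of these variables. Order $\mathbb Z^d$ lexicographically and let $\mathcal F_z=\sigma(\omega_y:y\le z)$. Then
$$F-\mathbb EF=\sum_z\mathbb E[D_zF\mid\mathcal F_z],\qquad \mathbb E[D_zF\mid\mathcal F_z]=\sum_{\max S=z}F_S.\tag{2.2}$$
The summands are martingale differences. The inequalities of Burkholder and Minkowski give, for $q\ge2$,
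$$\|F-\mathbb EF\|_{L^q}^2\le C_q\sum_z\|D_zF\|_{L^q}^2.\tag{2.3}$$

### 2.6 A short reading guide

Sections 3 and 4 derive bounds on Green's functions and harmonic functions from **E**. With (2.3), they give homogenization at some polynomial rate (Section 5). This rate yields heat kernel bounds (Section 6), and a second use of (2.3) gives the optimal rate in $d_W$ (Section 7). Section 8 proves the local limit theorem and its analog for gradients. Inserting both into (2.1) identifies the fluctuations (Sections 9 and 10).

## 3 Traps and Green's functions

Call the ball $V_r(x)$ *$\eta$-good* if the $\mathbf P_x$-law of $(X_{\tau_{V_r(x)}}-x)/r$ is within distance $\eta$ of $\varpi$. For fixed $\eta$ and $\varepsilon$, condition **E** shows that w.o.p. all balls of radius at least $N^\varepsilon$ are $\eta$-good.

**Lemma 3.1.** *There is $C$ such that for all small $\varepsilon>0$, w.o.p.:*

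(i) *$\mathbf P_x(\tau_{V_{N^\varepsilon}(x)}<T_x^+)\ge N^{-C\sqrt\varepsilon}$;*

(ii) *$\mathbf P_x(T_y<\tau_{V_{N^{2\varepsilon}}(x)})\ge N^{-C\sqrt\varepsilon}$ whenever $|x-y|\le N^\varepsilon$.*

**Proof.** Put $\ell=\log_2N$, $j_0=\lceil\frac14\log_2\ell\rceil$ and $J=\lceil\varepsilon\ell\rceil$. For $j_0\le j\le J$ let $M_j=\lceil(\ell/j)^{1/2}\rceil$. Then $M_{j+1}\le M_j\le2M_{j+1}$, and $M_j\ge(2\varepsilon)^{-1/2}$ is large. A *$j$-box* consists of the lattice points in $2^j(k+[0,1)^d)$, $k\in\mathbb Z^d$. Let $\Lambda_j$ be the family of $j$-boxes with $k\in[-2M_j,2M_j)^d$.

*Open boxes.* The measure $\varpi$ has full support on the sphere. We can thus fix $\eta_0$ so that the exit law of an $\eta_0$-good ball gives mass at least $c$ to every cap of aperture $1/10$. A $j$-box is *open* if its distance from $0$ exceeds $4d2^j$ and all balls of radius $2^j/10$ centered within distance $3d2^j$ of it are $\eta_0$-good. Otherwise it is *closed*.

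Start anywhere in an open box, and aim a bounded number of successive exits at the center of a given adjacent box. With probability at least $c$, the walk enters that box while staying within distance $4d2^j$ of the first. In particular it avoids $0$.

*Few boxes are closed.* Let $c_1=2^{-2d-3}$. Only a bounded number of boxes are near $0$. Each other box is closed with probability at most $2^{-qj}$, for any $q$ and large $N$, and this event is independent of all but a bounded number of the others. If more than $c_1M_j^2$ boxes of $\Lambda_j$ are closed, then at least $cM_j^2$ mutually independent ones are closed. Since $|\Lambda_j|\le C2^{2dj}$ and $jM_j^2\ge\ell$, this has probability at most
$$(|\Lambda_j|2^{-qj})^{cM_j^2}\le N^{-cq/2}$$
for large $q$. So w.o.p. each $\Lambda_j$ has at most $c_1M_j^2$ closed boxes.

Join each ordered pair in $\Lambda_j$ by the path of boxes that corrects the coordinates one after another. A given box lies on at most $d(4M_j)^{d+1}$ of these $(4M_j)^{2d}$ paths. As $d\ge3$, the proportion of paths containing a closed box is at most $c_1$.

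*Induction on $j$.* Set $w_{j_0}=C\ell^{3/4}$ and $w_{j+1}=w_j+CM_{j+1}$. Call a $j$-box *linked* if each of the following occurs with probability at least $e^{-w_j}$, without leaving $V_{N^{2\varepsilon}/2}$:

* the walk from $0$ hits the box before returning to $0$;
* the walk from any given point of the box hits $0$.

We claim that the proportion of unlinked boxes in $\Lambda_j$ is at most $2^{-d-2}$. For $j=j_0$ all boxes are linked by ellipticity, because $M_{j_0}2^{j_0}\le C\ell^{3/4}$.

Assume the claim for $j$. The $(j+1)$-boxes tiling $\Lambda_j$ form a proportion at least $2^{-d}$ of $\Lambda_{j+1}$, and more than half of them consist entirely of linked $j$-boxes. These form a set $S$ of density at least $2^{-d-1}$. A box joined to $S$ by an open path is linked, since the path can be followed in both directions. The remaining boxes have density at most $2^{d+1}c_1=2^{-d-2}$. This proves the claim.

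*Conclusion.* We have $w_J\le C\ell^{3/4}+C\sum_{j\le J}(\ell/j)^{1/2}\le C\sqrt\varepsilon\,\ell$. Some linked $J$-box lies outside $V_{N^\varepsilon}$, which gives (i). For (ii), run the construction around both $x$ and $y$. The two families $\Lambda_J$ differ by a shift of length at most $2^J$, and a box of one family meets at most $2^d$ boxes of the other. Hence some box linked to $x$ is covered by boxes linked to $y$. ∎

**Lemma 3.2.** *$G(x,y)\prec\langle x-y\rangle^{2-d}$. Consequently $\max_x\mathbf E_x\tau_{V_R(y)}\prec R^2$ for $R\ge1$.*

**Proof.** Take $y=0$. Away from $0$, the homogeneous function $\varphi(x)=(x\cdot A_0^{-1}x)^{(2-d+\varepsilon)/2}$ is strictly superharmonic for Brownian motion with covariance $A_0$. Hence, for small $\eta$ and large $|x|$, we have $\mathbf E_x\varphi(X_{\tau_V})\le\varphi(x)$ whenever $V=V_{|x|/2}(x)$ is $\eta$-good. The failure probabilities are summable, so w.o.p. this holds for every $x\in\mathbb Z^d$ with $|x|\ge N^\varepsilon$.

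The walk cannot visit $0$ during such a step. Optional stopping gives
$$\mathbf P_x(T_0<\infty)\le C(N^\varepsilon/|x|)^{d-2-\varepsilon}.$$
Thus $\mathbf P_x(T_0<\infty)\prec\langle x\rangle^{2-d}$. With Lemma 3.1(i), it follows that w.o.p. $\mathbf P_0(T_0^+=\infty)\ge\frac12N^{-C\sqrt\varepsilon}$. So $G(0,0)\prec1$, and $G(x,0)=\mathbf P_x(T_0<\infty)G(0,0)$ gives the claim. ∎

## 4 Estimates on harmonic functions

### 4.1 Regularity

**Lemma 4.1.** *Take $N=R$. W.o.p., every $u$ that is harmonic in $V_R$ and has values in $[0,1]$ satisfies*
$$|u(x)-u(y)|\le C(|x-y|/R)^{1/2}+R^{-1/4},\qquad x,y\in V_{R/2}.$$

**Proof.** We first construct a coupling. Let $r=|x-y|$ and let $\zeta$ have law $\varpi$. Set $\zeta'=-\zeta$ on two small antipodal caps around $\pm(x-y)/r$, and $\zeta'=\zeta$ elsewhere. By symmetry, $\zeta'$ has law $\varpi$.

The distance between $x+r\zeta/4$ and $y+r\zeta'/4$ equals $r$ off the caps. On the two caps, which have equal mass, it is close to $3r/2$ and to $r/2$. Now use strict concavity of the square root. If $V_{r/4}(x)$ and $V_{r/4}(y)$ are $\eta$-good with $\eta$ small, their exit points $x',y'$ can be coupled so that
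$$E|x'-y'|^{1/2}\le(1-c)r^{1/2}.\tag{4.1}$$

Fix $x_0\in V_{R/2}$ and a large constant $K$. On $V_R\times V_R$ consider
$$\Phi(x,y)=u(x)-u(y)-K(|x-y|/R)^{1/2}-R^{-1/4}1_{\{x\ne y\}}-10|y-x_0|/R.$$
Suppose its maximum is positive and attained at $(x,y)$. Then $0<r<R/K^2$ and $|y-x_0|<R/10$.

If $r>R^\varepsilon$, use (4.1). Since $u$ is harmonic,
$$E\Phi(x',y')-\Phi(x,y)\ge cK(r/R)^{1/2}-10r/R>0.$$
If $r\le R^\varepsilon$, let $x'$ be the position of the walk from $x$ when it hits $y$ or leaves $V_{R^{2\varepsilon}}(x)$. For small $\varepsilon$ and large $R$, Lemma 3.1(ii) gives
$$E\Phi(x',y)-\Phi(x,y)\ge R^{-1/4-C\sqrt\varepsilon}-2KR^{\varepsilon-1/2}>0.$$
Both cases contradict maximality. So $\Phi\le0$, and we take $y=x_0$. ∎

**Lemma 4.2.** *For $R\ge1$, $V=V_R(x)$ and every function $u$,*
$$|\nabla u|(x)\prec R^{-1}\max_{V\cup\partial V}|u|+R\max_V|\mathcal Lu|.$$

**Proof.** Take $x=0$, and first let $u$ be harmonic with values in $[0,1]$. We claim that there is $C_0$ with the following property. For each $\theta\in(0,1/4)$ there is $\eta>0$ such that
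$$\operatorname{osc}_{V_{\theta R+1}}u\le C_0\theta,$$
provided that $R\ge1/\eta$, the conclusion of Lemma 4.1 holds, and all balls with center in $V_R$ and radius in $[\eta R,R]$ are $\eta$-good.

Otherwise take counterexamples with $\eta\to0$. Along a subsequence, $u(R\,\cdot)$ converges uniformly on the ball of radius $1/2$ to a continuous function $v$. It satisfies $v(y)=\int v(y+r\zeta)\varpi(d\zeta)$ for all balls in this domain. The measure $\varpi$ is centered and has covariance $A_0/\operatorname{tr}A_0$. Mollification and Taylor's formula therefore show that $\sum(A_0)_{ij}\partial_i\partial_jv=0$. For suitable $C_0$, the interior gradient bound for $v$ gives a contradiction.

Choose $\theta$ with $C_0\le\theta^{-\varepsilon}$ and iterate the claim down to radius $N^\varepsilon$. W.o.p. this gives $|\nabla u|(0)\le C_\varepsilon(N^\varepsilon/R)^{1-\varepsilon}$, which settles the harmonic case.

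In general, let $u_j$ be harmonic in $V_{2^j}$ and equal to $u$ outside, for $1\le 2^j\le R$. With $m=\max_V|\mathcal Lu|$, Lemma 3.2 gives $|u-u_j|\prec4^jm$. The harmonic case then gives $|\nabla(u_j-u_{j+1})|(0)\prec2^jm$. Sum over $j$, and apply the harmonic case to the last $u_j$. ∎

### 4.2 Confinement

**Lemma 4.3.** *For $t\ge1$ and $\varepsilon>0$, the probability $\mathbf P_x(\sup_{s\le t}|X_s-x|>N^\varepsilon\sqrt t)$ is negligible.*

**Proof.** Let $R=N^{\varepsilon/2}\sqrt t$ and $u(y)=\mathbf E_yX_{\tau_R}$. Observe the walk at its successive exits from balls of radius $hR$ around the current position, up to the first such time that is at least $\tau_R$. Suppose all these balls are $\eta$-good, with $\eta\le h/4$.

Each step has a mean of length at most $\eta hR$, and it increases $|X|^2$ by at least $h^2R^2/2$ on average. The mean number of steps is thus at most $Ch^{-2}$. Choosing first $h$ and then $\eta$ small, we get
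$$|u(y)-y|\le3hR+C\eta R/h\le R/10.$$

By Lemma 4.2, the martingale $u(X_s)$ has jumps $\prec1$ in $V_{R/2}$. To leave this ball from $0$, it must move by at least $R/4$. Doob's inequality gives $\mathbf P_0(\tau_{R/2}\le t)\prec t/R^2$. So w.o.p. this probability is at most $1/2$, for all centers simultaneously. Traveling a distance $N^\varepsilon\sqrt t$ by time $t$ requires $\lfloor N^{\varepsilon/2}\rfloor$ consecutive exits of this kind. ∎

We may therefore restrict sums against $q_t(x,\cdot)$ or $q_t(\cdot,x)$ to $V_{N^\varepsilon\sqrt t}(x)$, with negligible error for functions of polynomial growth. Beyond polynomial distance, the Poisson tail of the number of jumps suffices. In particular, sup norms and Lipschitz constants need only be taken over this ball. We refer to this as *confinement*.

## 5 A first rate of convergence

Let $S_T=(I-T\mathcal L)^{-1}$, the transition operator at an exponential time of mean $T$. Let $m_T(x)$ and $a_T(x)$ be the mean and the second moment matrix of $y-x$ under $S_T(x,dy)$.

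**Lemma 5.1.** *There is a matrix $A$ such that, for $T=r^2$ a power of $2$,*
$$m_T(x)\prec r^{1/2},\qquad a_T(x)-TA\prec r^{3/2}.$$

**Proof.** Take $x=0$. Let $f$ be a monomial of degree $k\in\{1,2\}$, and put $u=S_Tf$. By confinement, $u(z)\prec(r+|z|)^k$. Since $\mathcal Lu=(u-f)/T$, Lemma 4.2 gives $|\nabla u|(z)\prec r^{-1}(r+|z|)^k$.

The resolvent identity reads $D_zu(0)=TS'_T(0,z)\delta_zu$. The factor $TS'_T(0,z)$ is at most $G'(0,z)$, and it is negligible for $|z|>N^\varepsilon r$. As $\sum_{|z|\le r}\langle z\rangle^{4-2d}\le Cr$, (2.3) gives
$$m_T-\mathbb Em_T\prec r^{1/2},\qquad a_T-\mathbb Ea_T\prec r^{3/2}.$$

For the means, use the identity
$$S_{2T}f-f=\sum_{j\ge0}2^{-j}S_T^j(S_Tf-f).$$
For $f(y)=y$ it yields $\mathbb Em_{2T}-2\mathbb Em_T\prec r^{1/2}$. Confinement gives $\mathbb Em_T/T\to0$. Summing over dyadic scales, we obtain $\mathbb Em_T\prec r^{1/2}$.

For $f(y)=y\otimes y$ we have $S_Tf-f=a_T+y\otimes m_T+m_T\otimes y$. Hence $\mathbb Ea_{2T}-2\mathbb Ea_T\prec r^{3/2}$. So $\mathbb Ea_T/T$ converges to a limit $A$ at the stated rate. ∎

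**Lemma 5.2.** *Let the derivatives of $\varphi(t,x)$ of orders one to three be bounded by $1$, and put $\varphi_L(t,x)=\varphi(t/L^2,x/L)$. For every stopping time $\sigma\le\tau_{N^C}$,*
$$\mathbf E_x\Big[\varphi_L(\sigma,X_\sigma)-\varphi_L(0,x)-\int_0^\sigma(\partial_t+\bar{\mathcal L})\varphi_L(t,X_t)\,dt\Big]\prec L^{-1/5}\Big(1+\frac{\mathbf E_x\sigma}{L^2}\Big).$$

**Proof.** Take $r$ of order $L^{4/5}$ and let $w=S_{r^2}\varphi_L$. By confinement, $w-\varphi_L\prec r/L$ and $\partial_t(w-\varphi_L)\prec r/L^3$. Taylor's formula and Lemma 5.1 give
$$\mathcal Lw=r^{-2}(w-\varphi_L)=\bar{\mathcal L}\varphi_L+O_\prec\big(r^{-3/2}L^{-1}+r^{-1/2}L^{-2}+rL^{-3}\big).$$
The error is $O_\prec(L^{-11/5})$. Apply Dynkin's formula to $w$. ∎

**Corollary 5.1.** *The matrix $A$ is a positive multiple of $A_0$. For some $\gamma\in(0,1/4)$, all $t\ge1$ and all $h$ with $\|h\|_{C^{1/2}}\le1$,*
$$d_W\big(q_t(x,\cdot),g_t(\cdot-x)\big)\prec t^{1/2-\gamma},\tag{5.1}$$
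$$L^{-2}\,\mathbf E_0\int_0^{\tau_L}h(X_t/L)\,dt=\int\bar G_Bh+O_\prec(L^{-\gamma}).\tag{5.2}$$

**Proof.** Apply Lemma 5.2 with $\sigma=\tau_L$ to truncated quadratic functions. With **E**, this shows that $L^{-2}\mathbf E_0[\tau_L]A\to A_0/\operatorname{tr}A_0$ in probability. The first claim follows.

For (5.1), let $f$ be $1$-Lipschitz and $L=\sqrt t$. Apply the lemma up to time $t$ to $\varphi(s,\cdot)=\bar P_{1-s+\theta^2}f$, using confinement. The error in rescaled units is $O_\prec(\theta+\theta^{-5}L^{-1/5})$.

For (5.2), mollify $h$ on scale $\theta$ to obtain $h_\theta$. Solve $\bar{\mathcal L}\varphi=-h_\theta$ in the unit ball with zero boundary values. By Schauder's estimates, $\varphi$ has an extension of $C^3$-norm $O(\theta^{-2})$. The error is $O_\prec(\theta^{1/2}+\theta^{-2}L^{-1/5})$.

In both cases, take $\theta$ to be a small negative power of $L$. ∎

## 6 Estimates on the heat kernel

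**Lemma 6.1.** *Let $|f|\le1$, and let $o(r)$ be the oscillation of $(s,y)\mapsto P_sf(y)$ on $[(t-r^2)_+,t]\times V_r(x)$. Then $o(r)\prec r/\sqrt t$ for $r,t\ge1$.*

**Proof.** *Step 1: continuity on a small scale.* Differentiating the Poisson weights in $P_T=e^{-T}\sum_nT^np^n/n!$ gives $\|\mathcal LP_Tf\|_\infty\le T^{-1/2}$. Lemma 4.2 with radius $T^{1/4}$ then gives $|\nabla P_Tf|\prec T^{-1/4}$. So on a box of polynomial size, $P_Tf$ agrees with a function $h$ on $\mathbb R^d$ satisfying $|h|\le1$ and $\operatorname{Lip}h\prec T^{-1/4}$.

*Step 2: comparison with the Gaussian semigroup.* For $T\le s\le3T$ choose $s_0=0$, $s_1\in[\sqrt T,2\sqrt T)$ and $s_{j+1}=2s_j$, so that the sequence ends at $s$. Then
$$P_sh-\bar P_sh=\sum_jP_{s-s_{j+1}}\big(P_{s_{j+1}-s_j}-\bar P_{s_{j+1}-s_j}\big)\bar P_{s_j}h.$$
Since $\operatorname{Lip}\bar P_{s_j}h\prec s_{j+1}^{-1/2}$, the $j$th term is $\prec s_{j+1}^{-\gamma}$ by (5.1). Hence
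$$P_{T+s}f=\bar P_sh+O_\prec(T^{-\gamma/2}).$$

*Step 3: iteration.* Let $R\le\sqrt t$. Apply Step 2 with $T=R^2/4$, starting from time $t-R^2$. By confinement, we may first subtract a constant from the initial function and cut it off outside $V_{N^\varepsilon R}(x)$. The function $\bar P_sh$ oscillates by at most $Cr/R$ on a cylinder of radius $r\le R/2$. Thus, w.o.p. and up to a negligible term,
$$o(r)\le N^\varepsilon\,\frac rR\,o(N^\varepsilon R)\qquad\text{for }R^{1-\gamma}\le r\le R.$$

Start with $r\ge N^{\sqrt\varepsilon}$, take $R=r^{1/(1-\gamma)}\wedge\sqrt t$, and repeat with $N^\varepsilon R$ in place of $r$. The radius exceeds $\sqrt t$ after at most $C/\sqrt\varepsilon$ steps. Each step loses a factor $N^{2\varepsilon}$ in $o(r)/r$. So $o(r)\le N^{C\sqrt\varepsilon}r/\sqrt t$. Smaller $r$ are covered by monotonicity. ∎

Put $k_t(x)=\langle t\rangle^{-d/2}\langle x/\langle t\rangle^{1/2}\rangle^{-10d}$. We often use the bound
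$$\int_0^\infty\langle t\rangle^{-a}k_t(x)\,dt\le C\langle x\rangle^{2-d-2a},\qquad 0\le a\le1.\tag{6.1}$$

**Proposition 6.1.** *For $t\ge0$,*
$$q_t(x,y)\prec k_t(x-y),\qquad \nabla_eq_t(x,y)\prec\langle t\rangle^{-1/2}k_t(x-y).$$
*In particular, $|\nabla P_tf|\prec\operatorname{Lip}f$.*

**Proof.** Confinement supplies the spatial decay, so we only need the bounds $t^{-d/2}$ and $t^{-(d+1)/2}$ for large $t$. Let $M(t)=\max_xq_t(x,y)$ and $\hat M(t)=1\vee t^{d/2}M(t)$. Suppose $\hat M(t)>1$, let $x$ attain the maximum, and put
$$r=N^{-\varepsilon}\sqrt t\,M(t)/M(t/2).$$

If $r\ge1$, apply Lemma 6.1 to $q_{t/2}(\cdot,y)$. W.o.p. we get $q_s(\cdot,y)\ge M(t)/2$ on $[t-r^2,t]\times V_r(x)$. This ball contains a point $x'$ with $|x'-y|\ge r/2$. By Lemma 3.2,
$$r^2M(t)/2\le G(x',y)\prec r^{2-d}.$$
Hence $M(t)\prec r^{-d}$, which also holds trivially if $r<1$. Rearranging gives $\hat M(t)^{d+1}\prec\hat M(t/2)^d$.

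Start from $\hat M(t)\le t^{d/2}$ and iterate $k$ times. The exponent is multiplied by $(d/(d+1))^k$, so $\hat M(t)\prec1$. The gradient bound follows from Lemma 6.1 with $r=1$. ∎

## 7 The optimal rate in Wasserstein distance

Let $\hat q_t=\mathbb Eq_t(0,\cdot)$ and $\tilde P_t=P_t-\mathbb EP_t$. All times in this section are at least $1$.

### 7.1 The random part

**Proposition 7.1.** (i) *$d_W(q_t(0,\cdot),\hat q_t)\prec t^{1/2-\beta}$.*

(ii) *If $d=3$ and $f$ is deterministic and $1$-Lipschitz, then $\tilde P_tf(x)-\tilde P_tf(x')\prec|x-x'|^{1/2}$.*

**Proof.** (i) Put $L=\sqrt t$ and let $B$ be a cube of side $r$. Split the integral in (2.1) at $t/2$. Proposition 6.1 and (6.1) give
$$D_zq_t(0,B)\prec(r/L)^d\Big(L^{-1}\langle z\rangle^{2-d}\langle z/L\rangle^{-d}+(r+\operatorname{dist}(z,B))^{1-d}\Big).$$
By (2.3),
$$q_t(0,B)-\hat q_t(B)\prec(r/L)^d\big(L^{-2\beta}+r^{1-d/2}\big).$$

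Restrict a $1$-Lipschitz function $f$ to a cube around $0$ whose side is a power of $2$ of order $N^\varepsilon L$. Let $f_r$ be obtained by averaging $f$ over the dyadic subcubes of side $r$. Up to a constant, $f=\sum_r(f_r-f_{2r})$. Each summand is bounded by $Cr$ and is constant on cubes of side $r$. Therefore
$$\tilde P_tf(0)\prec\sum_rr\big(L^{-2\beta}+r^{1-d/2}\big)\prec L^{1-2\beta}.$$

(ii) Let $r=|x-x'|$. By (2.1), $D_z(P_tf(x)-P_tf(x'))$ is $\prec\langle z-x\rangle^{-1}+\langle z-x'\rangle^{-1}$. For $|z-x|\ge Cr$, the gradient bound improves this to $r|z-x|^{-2}$. The squares sum to $O(r)$, and (2.3) applies. ∎

### 7.2 The averaged part

**Proposition 7.2.** *Let $\alpha=1/8$ for $d=3$ and $\alpha=0$ for $d\ge4$. Then*
$$w(t):=d_W(\hat q_t,g_t)\prec t^\alpha.$$

**Proof.** For deterministic $1$-Lipschitz $f$,
$$(\hat q_{s+t}-\hat q_s*\hat q_t)(f)=\mathbb E[P_s\tilde P_tf(0)]=\mathbb E[\tilde P_s\tilde P_tf(0)].$$
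For $d\ge4$ the middle expression is $\prec1$. For $d=3$, the function $\tilde P_tf$ is $\frac12$-Hölder with constant $\prec1$. Jensen's inequality then gives
$$\tilde P_s\tilde P_tf(0)\prec d_W(q_s(0,\cdot),\hat q_s)^{1/2}\prec s^{1/8}.$$
In both cases,
$$d_W(\hat q_{s+t},\hat q_s*\hat q_t)\prec(s+t)^\alpha.\tag{7.1}$$

Let $m(t)$ and $c(t)$ be the mean and the second moment matrix of $\hat q_t$. By (7.1) and confinement,
$$m(2t)-2m(t)\prec t^\alpha,\qquad c(2t)-2c(t)-2m(t)\otimes m(t)\prec t^{1/2+\alpha}.$$
By (5.1), $m(t)/t\to0$ and $c(t)/t\to A$. Dyadic summation gives
$$m(t)\prec t^\alpha,\qquad c(t)-tA\prec t^{1/2+\alpha}.\tag{7.2}$$

Let $T=Kt$ with $K\in\mathbb N$. By (7.1), $d_W(\hat q_T,\hat q_t^{*K})\prec KT^\alpha$. Now replace the $K$ factors $\hat q_t$ by $g_t$, one at a time. This requires testing $\hat q_t-g_t$ against translates of $\bar P_{jt}f$, for $0\le j<K$.

The term $j=0$ is at most $w(t)$. For $j\ge1$, the derivatives of $\bar P_{jt}f$ of orders one, two and three are $O(1)$, $O((jt)^{-1/2})$ and $O((jt)^{-1})$. By (7.2), the quadratic Taylor polynomial contributes $O_\prec(t^\alpha)$. The remainder has gradient $O(|y|^2/(jt))$, so it contributes $O_\prec(w(t)/j)$ plus a negligible term. Altogether,
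$$w(T)\prec KT^\alpha+w(T/K).$$

Take $K=\lceil T^a\rceil$, iterate $k$ times, and finish with $w(t)\prec\langle t\rangle^{1/2}$. This gives $w(T)\prec T^{a+\alpha}+T^{(1-a)^k/2}$. Choose $a$ small and then $k$ large. ∎

The two propositions together give
$$d_W\big(q_t(x,\cdot),g_t(\cdot-x)\big)\prec t^{1/2-\beta}.\tag{7.3}$$

## 8 Proofs of the main results on transition probabilities

### 8.1 The invariant measure and the local estimate

**Lemma 8.1.** *Let $1\le s\le s'\le3s$. Then*
$$q_{s'+s}(x,y)=\sum_zg_{s'}(z-x)q_s(z,y)+O_\prec\big(s^{-\beta}k_s(x-y)\big).\tag{8.1}$$
*If $h:\mathbb R^d\to\mathbb R$ satisfies $|h(y)|+\sqrt s\operatorname{Lip}h\le H$, then*
$$\sum_xh(x)q_{s'+s}(x,y)=\sum_z\bar P_{s'}h(z)\,q_s(z,y)+O_\prec(Hs^{-\beta}).\tag{8.2}$$

**Proof.** Apply (7.3) to the multilinear interpolation of $q_s(\cdot,y)$, whose Lipschitz constant is $\prec s^{-(d+1)/2}$. Replacing the Gaussian integral by a lattice sum costs $O_\prec(s^{-(d+1)/2})$. Confinement supplies the decay, and (8.1) follows.

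For (8.2), multiply by $h(x)$ and sum, using
$$\sum_xh(x)g_{s'}(z-x)=\bar P_{s'}h(z)+O\big(Hs^{-1/2}\langle(z-y)/\sqrt s\rangle\big).\qquad∎$$

Put $\rho_t(y)=\sum_xq_t(x,y)$, which has mean one. By (8.2) with $h=1$, $\rho_t(y)$ converges in every $L^q(\mathbb P)$. The limit $\rho(y)$ is stationary, has mean one, and satisfies
$$\rho(y)\prec1,\qquad\rho(y)-\rho_t(y)\prec t^{-\beta}.\tag{8.3}$$
Letting $t\to\infty$ in $\rho_tP_s=\rho_{t+s}$ shows that $\rho$ is invariant.

**Proposition 8.1.** *For $T\ge1$,*
$$q_T(x,y)=\rho(y)g_T(x-y)+O_\prec\big(T^{-\beta}k_T(x-y)\big).$$

**Proof.** We may assume $T\ge4$. For $1\le s\le T/2$, put
$$h_s(z)=g_{T-s}(z-x)-g_T(y-x),\qquad I(s)=\sum_zh_s(z)q_s(z,y).$$
Then $\bar P_sh_{2s}=h_s$, and
$$|h_s(y)|+\sqrt s\operatorname{Lip}h_s\le C\sqrt s\,T^{-(d+1)/2}.$$
By (8.2), $I(2s)-I(s)\prec s^{1/2-\beta}T^{-(d+1)/2}$. For $s\le2$ we have $I(s)\prec T^{-(d+1)/2}$ directly. Since $\beta\le1/2$, dyadic summation gives
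$$I(s)\prec s^{1/2-\beta}T^{-(d+1)/2}.\tag{8.4}$$
By (8.1),
$$q_T(x,y)=I(T/2)+\rho_{T/2}(y)g_T(y-x)+O_\prec(T^{-d/2-\beta}).$$
Now use (8.3), (8.4) and confinement. ∎

**Lemma 8.2.** *$1/\rho(y)\prec1$.*

**Proof.** Let $r=N^\varepsilon$. By confinement, the walks started in $V_{r-r^{2/3}}(y)$ are still in $V_r(y)$ at time $r$, up to negligible probability. So the average of $\rho_r$ over $V_r(y)$ is at least $1-o(1)$. By (8.3), w.o.p. some $x\in V_r(y)$ has $\rho(x)\ge1/2$.

Invariance implies that $\rho(y)$ is at least $\rho(x)$ times the mean number of visits to $y$ before the walk from $x$ returns to $x$. That is,
$$\rho(y)\ge\rho(x)\,G(x,y)/G(x,x).$$
Lemmata 3.1(ii) and 3.2 finish the proof. ∎

### 8.2 Gradients

Let $\chi_t(x)=\mathbf E_xX_t$. By (7.3), $\chi_t-\mathrm{id}\prec\langle t\rangle^{1/2-\beta}$. For $s\le t$, Proposition 6.1 gives
$$\nabla_e(\chi_{t+s}-\chi_t)=\nabla_eP_t(\chi_s-\mathrm{id})\prec\langle t\rangle^{-\beta}.$$
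Hence $\chi_t-\chi_t(0)$ converges to a function $\chi$. Its gradient $\nabla_e\chi$ is stationary with mean $e$, and
$$\nabla_e\chi\prec1,\qquad\nabla_e(\chi-\chi_t)\prec\langle t\rangle^{-\beta}.\tag{8.5}$$
Moreover, $\partial_t\chi_t=\mathcal L\chi_t\to\mathcal L\chi$ in $L^2(\mathbb P)$, while $\chi_t(x)=o(t)$. Therefore $\mathcal L\chi=0$.

**Proposition 8.2.** *For $T\ge1$,*
$$\nabla_eq_T(x,y)=\rho(y)\,\nabla_e\chi(x)\cdot\nabla g_T(x-y)+O_\prec\big(T^{-1/2-\beta}k_T(x-y)\big).$$

**Proof.** Again assume $T\ge4$. By Propositions 6.1 and 8.1, the left side equals
$$\rho(y)\,\nabla_eP_{T/2}[g_{T/2}(\cdot-y)](x)$$
up to the stated error. Put
$$h_s(z)=g_{T-s}(z-y)-z\cdot\nabla g_T(x-y),\qquad I(s)=\nabla_eP_sh_s(x).$$
Then $\bar P_sh_{2s}=h_s$ and $|\nabla h_s(z)|\le C(|z-x|+\sqrt s)T^{-(d+2)/2}$. By (7.3) and Proposition 6.1,
$$I(2s)-I(s)=\nabla_eP_s(P_s-\bar P_s)h_{2s}(x)\prec s^{-1/2}\,s^{1/2-\beta}\,s^{1/2}\,T^{-(d+2)/2}.$$
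Also $I(s)\prec T^{-(d+2)/2}$ for $s\le2$. Summing gives $I(T/2)\prec T^{-(d+1)/2-\beta}$. The linear function subtracted in $h_s$ contributes $\nabla_e\chi_{T/2}(x)\cdot\nabla g_T(x-y)$. Now use (8.5) and confinement. ∎

Integrating the two propositions in time, we get for $x\ne y$
$$G(x,y)=\rho(y)\bar G(x-y)+O_\prec(|x-y|^{2-d-2\beta}),\tag{8.6}$$
$$\nabla_eG(x,y)=\rho(y)\nabla_e\chi(x)\cdot\nabla\bar G(x-y)+O_\prec(|x-y|^{1-d-2\beta}).\tag{8.7}$$

### 8.3 Discrete time

**Lemma 8.3.** *Let $\beta'=2\beta/(1+2\beta)$, which is $1/3$ for $d=3$ and $1/2$ for $d\ge4$. If $x-y$ has the parity of $n$, then*
$$p^n(x,y)=2q_n(x,y)+O_\prec(n^{-d/2-\beta'}).$$

**Proof.** Since $\mathcal L\chi=0$, Proposition 8.2 gives $\mathcal LP_tf\prec t^{-1/2-\beta}\|f\|_\infty$. Applying this twice,
$$\mathcal L^2P_tf\prec t^{-1-2\beta}\|f\|_\infty.$$

Let $J=(I+p)^2/4$. Write $p^2=\kappa I+(1-\kappa)S$ with $S$ stochastic, and expand powers of $p^2$ binomially. The second differences of a binomial law with $m$ trials have $\ell^1$-norm $O(1/m)$. As $4J\mathcal L^2=(I-p^2)^2$, it follows that
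$$\|J\mathcal L^2p^mf\|_\infty\le Cm^{-1}\|f\|_\infty.$$

With $U=\sum_{k\ge0}\mathcal L^k/(k+2)!$ we have
$$J(P_n-p^n)=\sum_{j<n}UJ\mathcal L^2p^{n-1-j}P_j,$$
and all these operators commute. Use the binomial bound for $j\le n^{1/(1+2\beta)}$, and the bound on $\mathcal L^2P_j$ for larger $j$. This gives $J(P_n-p^n)f\prec n^{-\beta'}\|f\|_\infty$.

Let $n=k+l$ with $|k-l|\le1$, and put $M(n)=\max_xp^n(x,y)$. From $p^n-P_n=(p^k-P_k)p^l+(p^l-P_l)P_k$ we obtain
$$J(p^n-P_n)1_{\{y\}}\prec n^{-\beta'}\big(M(l)+n^{-d/2}\big).$$
Since $p^n\le4Jp^n$, this implies $M(n)\prec n^{-d/2}+n^{-\beta'}M(l)$. A bounded number of iterations gives $M(n)\prec n^{-d/2}$. So the last display is $\prec n^{-d/2-\beta'}$.

Finally, $Jp^{n-1}(x,y)=p^n(x,y)/2$ by parity. By Proposition 6.1, $JP_{n-1}(x,y)-q_n(x,y)\prec n^{-(d+1)/2}$. ∎

**Proof of Theorem 2.1.** Part (i) follows from (8.3) and Lemma 8.2. Part (ii) follows from Proposition 8.1 and Lemma 8.3 for $|y|\le n$. For $|y|>n$ we have $p^n(0,y)=0$, and $\sum_{|y|>n}\rho(y)g_n(y)$ has exponentially small mean.

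For $d=3$, part (iii) is a consequence of Theorem 2.3, proved below. Let $d\ge4$ and suppose $n^{(d+1)/2}\mathcal E_n\to0$ in probability. By stationarity, the same holds for the starting points $e$. Insert these approximations into
$$p^{n+1}(0,y_n)=\sum_e\omega_0(e)p^n(e,y_n),$$
where $y_n$ has the parity of $n+1$ and $y_n/\sqrt n\to y$. This gives $\rho(y_n)\,b\cdot\nabla g_1(y)\to0$ in probability. Since $y$ is arbitrary, $b=0$. ∎

**Proof of Corollary 2.1.** Part (i) follows from (8.6), Lemma 8.2 and Borel–Cantelli.

For (ii), let $G_L(x,y)=G(x,y)-\mathbf E_xG(X_{\tau_L},y)$ be the Green's function of $V_L$. Take $x\in V_{L/2}$ and $y$ on the inner boundary of $V_{3L/4}$. Apply (8.6) to both terms. Then apply Lemma 5.2 to the $\bar{\mathcal L}$-harmonic function in the unit ball with boundary values $\bar G(\cdot-y/L)$. With Lemma 8.2, w.o.p. the ratio $L^{d-2}G_L(x,y)/\rho(y)$ is within $o(1)$ of the Green's function of the unit ball at $(x/L,y/L)$. It therefore lies between two positive constants.

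By balayage, $u$ agrees on $V_{3L/4}$ with $\sum_yG_L(\cdot,y)\nu(y)$ for some $\nu\ge0$ carried by these $y$. This proves the Harnack inequality. Applying it to $u-\inf u$ gives the last claim. ∎

## 9 Proofs of the main results on fluctuations

### 9.1 The effective noise

Define
$$\Xi_z=\rho'(z)\,\delta_z\chi,\qquad\xi_z=\mathbb E[\Xi_z\mid\mathcal F_z].$$
Let $F_t=t^{-1}\sum_{x\in V_t}\chi_t(x)$. By (2.1), (8.3) and (8.5),
$$D_zF_t=\frac1t\int_0^t\sum_{x\in V_t}q'_s(x,z)\,\delta_z\chi_{t-s}\,ds\longrightarrow\Xi_z\quad\text{in }L^2(\mathbb P).\tag{9.1}$$
By (2.2), the $\xi_z$ are therefore stationary martingale differences. They have all moments.

We use (2.2) in the following form. If $D_zF=\Xi_z\cdot a_z+e_z$ with $(a_z)$ deterministic and square summable, then
$$\Big\|F-\mathbb EF-\sum_z\xi_z\cdot a_z\Big\|_{L^q}^2\le C_q\sum_z\|e_z\|_{L^q}^2.\tag{9.2}$$

Letting $t\to\infty$ in (2.1), which Proposition 6.1 allows, we also get
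$$D_z\rho(y)=\rho'(z)\,\delta_zG(\cdot,y),\qquad D_z\nabla_e\chi(x)=\nabla_eG'(x,z)\,\delta_z\chi.\tag{9.3}$$

**Lemma 9.1.** *For $r\ge1$ and every $w:\mathbb Z^d\to\mathbb R$ that is either deterministic or supported in $V_{N^C}$,*
$$\sum_y(\rho(y)-1)w(y)\prec r^{-1/2}\|w\|_1+r^{1/2}\|\nabla w\|_1.$$

**Proof.** By (9.3), $D_z\rho(y)\prec\langle z-y\rangle^{1-d}$. By (2.3), the average of $\rho-1$ over a cube of side $l$ is $\prec l^{1-d/2}\le l^{-1/2}$.

We may assume that $r$ is a power of $2$. Let $w_l$ be the average of $w$ over dyadic cubes of side $l$. Then $w=w_r+\sum_{l<r}(w_l-w_{2l})$, and Poincaré's inequality gives $\|w_l-w_{2l}\|_1\le Cl\|\nabla w\|_1$. Sum over $l$. ∎

**Lemma 9.2.** *Let $f$ be deterministic.*

(i) *If $|f(x)|+|\nabla f(x)|\le\langle x\rangle^{-2d}$ and $f_L=f(\cdot/L)$, then*
$$\sum_y(\rho(y)-1)f_L(y)=\xi(\nabla\bar G*f_L)+O_\prec(L^{(d+1)/2}).$$

(ii) *If $d=3$, $t\ge1$ and $f$ is $1$-Lipschitz, then*
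$$(P_t-\bar P_t)f(x)=\xi\Big(\int_0^tg_s(\cdot-x)\,\nabla\bar P_{t-s}f\,ds\Big)+O_\prec(t^{1/8}).$$

**Proof.** (i) Call the left side $F$. It has mean zero. Fix $z$ and put $w(y)=f_L(y)\nabla\bar G(z-y)1_{\{y\ne z\}}$. By (9.3) and (8.7),
$$D_zF=\Xi_z\cdot\sum_y\rho(y)w(y)+O_\prec\big(L^{1/2}\langle z/L\rangle^{1-d}\big).$$
We have $\|w\|_1+L\|\nabla w\|_1\prec L\langle z/L\rangle^{1-d}$. Lemma 9.1 with $r=L$ thus lets us replace $\rho$ by $1$ within the same error. We may then replace $\sum_yw(y)$ by the average of $\nabla\bar G*f_L$ over $z+[0,1)^d$, at the smaller cost $O_\prec(\langle z/L\rangle^{1-d})$. Apply (9.2).

(ii) The mean is $\prec t^{1/8}$ by Proposition 7.2. For $\tau\ge1$, Proposition 8.2 gives
$$\delta_zP_\tau f=\delta_z\chi\cdot\sum_y\rho(y)\nabla g_\tau(z-y)(f(y)-f(z))+O_\prec(\tau^{-1/4}).$$
By Lemma 9.1 with $r=\sqrt\tau$,
$$\delta_zP_\tau f=\delta_z\chi\cdot\nabla\bar P_\tau f(z)+O_\prec(\langle\tau\rangle^{-1/4}).$$
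This also holds for $\tau<1$. Insert it, together with Proposition 8.1, into (2.1). For $z\neq x$,
$$D_zP_tf(x)=\Xi_z\cdot\int_0^tg_s(z-x)\nabla\bar P_{t-s}f(z)\,ds+e_z,$$
where
$$e_z\prec\int_0^tk_s(z-x)\big(\langle s\rangle^{-1/4}+\langle t-s\rangle^{-1/4}\big)ds\le C\langle z-x\rangle^{-3/2}\langle(z-x)/\sqrt t\rangle^{-1}.$$
The same bound covers the passage to cell averages, after which it holds at $z=x$ too. The squares of these errors sum to $O_\prec(1)$. Apply (9.2). ∎

### 9.2 The limit theorems

**Proof of Theorem 2.2.** (i) The field $\xi_z$ has only Hoeffding components with $\max S=z$. Let $\xi_z^{(m)}$ be the sum of those with $S\subset V_m(z)$. This field has finite range of dependence and is uncorrelated. So the central limit theorem for finitely dependent fields applies to it, for continuous compactly supported $a$.

The differences $\xi_z-\xi_z^{(m)}$ are also uncorrelated, and they tend to zero in $L^2(\mathbb P)$. Together with $\|W_L(a)\|_{L^2(\mathbb P)}\le C\|a\|_{L^2}$, this proves (i).

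(ii) If $v\cdot b=0$ almost surely, then $v\cdot\chi(x)=v\cdot x$. Hence $v\cdot\Xi_z=0$ and $Qv=0$.

Conversely, let $Qv=0$, so that $v\cdot\xi_z=0$ for all $z$. By (9.1) and (2.2), every Hoeffding component of $v\cdot F_t$ tends to zero. Therefore $v\cdot D_zF_t$ tends weakly to zero, and (9.1) gives $v\cdot\Xi_z=0$. Since $\rho'>0$, we get $v\cdot\delta_z\chi=0$. By (9.3) and (2.3), $v\cdot\nabla_e\chi$ is deterministic, so it equals its mean $v\cdot e$. Now $\mathcal L\chi=0$ gives $v\cdot b=0$.

(iii) This is Lemma 9.2(i) after rescaling. The limit field has spectral density $4\,k\cdot Qk/(k\cdot Ak)^2$. Under isotropy, both $A$ and this density are invariant under the lattice isometries. So $A$ and $Q$ are scalar, and the density is a multiple of $|k|^{-2}$. ∎

**Proof of Theorem 2.3.** By Lemma 8.3, we may replace $p^n/2$ by $q_n$. Put $s=n^{19/20}$, $t=n-s$ and $\varphi=g_s(\cdot-y_n)$. Let
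$$E(z)=q_t(0,z)-\rho(z)g_t(z),\qquad h(z)=g_t(z)-g_n(y_n).$$
By invariance of $\rho$,
$$q_n(0,y_n)-\rho(y_n)g_n(y_n)=\sum_zE(z)q_s(z,y_n)+\sum_z\rho(z)h(z)q_s(z,y_n).$$

The second sum is $\prec s^{1/4}n^{-2}$. To see this, write $\rho=1+(\rho-1)$. Use (8.4) for the first part, and Lemma 9.1 with $w=h\,q_s(\cdot,y_n)$ and $r=\sqrt s$ for the second.

By Proposition 8.1, the first sum equals $\rho(y_n)\sum_zE(z)\varphi(z)+O_\prec(n^{-7/4}s^{-1/4})$. Further,
$$\sum_zE(z)\varphi(z)=(P_t-\bar P_t)\varphi(0)-\sum_z(\rho(z)-1)g_t(z)\varphi(z)+O(n^{-3/2}s^{-1/2}).$$
We have $\operatorname{Lip}\varphi\le Cs^{-2}$ and $g_t\varphi=g_n(y_n)\,g_{st/n}(\cdot-ty_n/n)$. Apply both parts of Lemma 9.2, the first after a translation. The right side becomes $\xi(a_n)+O_\prec(n^{1/8}s^{-2}+n^{-3/2}s^{-1/2})$, where
$$a_n(z)=\int_s^ng_{n-\tau}(z)\nabla g_\tau(z-y_n)\,d\tau-g_n(y_n)\int_{st/n}^\infty\nabla g_\tau(z-ty_n/n)\,d\tau.$$
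All errors are smaller than $n^{-7/4}$ by a power of $n$. By Lemma 8.2, this remains true after division by $\rho(y_n)$.

It remains to show that $n^{5/2}a_n(\sqrt n\,\cdot)\to K_y$ in $L^2(\mathbb R^3)$. We use $\|\nabla^jg_\tau\|_{L^2}=C_j\tau^{-3/4-j/2}$. In the last integral, replacing $st/n$ by $s$ and $ty_n/n$ by $y_n$ costs $O((s/n)^{1/4})$ in rescaled units. The integrand defining $K_y$ has $L^2$-norm $O(\tau^{-3/4}+(1-\tau)^{-3/4})$ for $\tau<1$, and $O(\tau^{-5/4})$ for $\tau>1$. So dominated convergence applies.

Finally, $K_y(z)+g_1(y)\nabla\bar G(z-y)$ decays faster than any power of $|z|$. Hence $\int K_y\cdot QK_y>0$ whenever $Q\ne0$. ∎

## 10 Proof of the main results on exit laws and sojourn times

**Proof of Theorem 2.4.** Let $u\in C_c^\infty(\mathbb R^d)$ satisfy $\bar{\mathcal L}u=\lambda$ on the unit ball, with $\lambda$ constant. Put $u_L=u(\cdot/L)$ and
$$F(x)=\mathbf E_xu_L(X_{\tau_L})-u_L(x)-\lambda L^{-2}\mathbf E_x\tau_L.$$
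We show that $F\prec L^{-2\beta}$, and that $\sqrt L\,F(0)\simeq W_L(\bar G_B\nabla u)$ for $d=3$. The theorem then follows by applying this to a smooth extension of the solution $u$, and to a truncation of $|x|^2$. In both cases, the overshoot at the boundary costs $O(1/L)$.

Let $s=L^{2-a}$ with $a>0$ small, and define
$$R=(P_s-\bar P_s)u_L,\qquad w=\frac1s\int_0^sP_\sigma u_L\,d\sigma.$$
The function $\bar{\mathcal L}u-\lambda$ vanishes to infinite order on the closed ball. So for $\sigma\le s$ we have $\bar P_\sigma u_L=u_L+\lambda\sigma L^{-2}$ on $V_L\cup\partial V_L$, up to a negligible error. On this set, again up to negligible errors,
$$\mathcal Lw=\lambda L^{-2}+R/s,\qquad w-u_L-\tfrac12\lambda sL^{-2}\prec s^{1/2-\beta}/L.$$
The second bound is (7.3). Dynkin's formula gives
$$F(x)=\frac1s\,\mathbf E_x\int_0^{\tau_L}R(X_t)\,dt+O_\prec(s^{1/2-\beta}/L).\tag{10.1}$$
Since $R\prec L^{-2\beta}$, we get $F\prec L^{a-2\beta}$ for every $a>0$. This proves (i).

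Now let $d=3$ and fix $a<\gamma$. The error in (10.1) is $O_\prec(L^{-1/2-a/4})$. By Proposition 7.2, $R=\tilde P_su_L+O_\prec(L^{-3/4})$. Extend lattice functions to $\mathbb R^3$ by interpolation. By Proposition 7.1, the function $L^{1/2}\tilde P_su_L(L\,\cdot)$ has $C^{1/2}$-norm $\prec1$ near the unit ball. Hence (5.2) gives
$$F(0)=\frac{L^2}s\int\bar G_B(y)R(Ly)\,dy+O_\prec(L^{-1/2-c})$$
for some $c>0$.

Insert Lemma 9.2(ii) for $R$. It remains valid at non-integer points, because its kernel changes by $O(\operatorname{Lip}f)$ in $L^2$ when $x$ moves a bounded distance. We obtain $\sqrt L\,F(0)\simeq W_L(a_L)$, where, with $\theta=L^{-a}$,
$$a_L=\frac1\theta\int_0^\theta(\bar P_\sigma\bar G_B)\,\nabla\bar P_{\theta-\sigma}u\,d\sigma.$$
Since $\bar G_B\in L^2(\mathbb R^3)$, we have $a_L\to\bar G_B\nabla u$ in $L^2$. This proves (ii). ∎

## References

[AKM] S. Armstrong, T. Kuusi, J.-C. Mourrat. *Quantitative Stochastic Homogenization and Large-Scale Regularity.* Springer, 2019.

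[AL] M. Avellaneda, F.-H. Lin. Compactness methods in the theory of homogenization. *Comm. Pure Appl. Math.* 40 (1987).

[AS] S. Armstrong, C. Smart. Quantitative stochastic homogenization of convex integral functionals. *Ann. Sci. Éc. Norm. Supér.* 49 (2016).

[B1] E. Baur. Long-time behavior of random walks in random environment. arXiv:1309.3419 (2013).

[B2] E. Baur. An invariance principle for a class of non-ballistic random walks in random environment. *Probab. Theory Related Fields* 166 (2016).

[BB] E. Baur, E. Bolthausen. Exit laws from large balls of (an)isotropic random walks in random environment. *Ann. Probab.* 43 (2015).

[BCR] N. Berger, M. Cohen, R. Rosenthal. Local limit theorem and equivalence of dynamic and static points of view for certain ballistic random walks in i.i.d. environments. *Ann. Probab.* 44 (2016).

[BH] M. Barlow, B. Hambly. Parabolic Harnack inequality and local limit theorem for percolation clusters. *Electron. J. Probab.* 14 (2009).

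[BK] J. Bricmont, A. Kupiainen. Random walks in asymmetric random environments. *Comm. Math. Phys.* 142 (1991).

[BSW] M. Biskup, M. Salvi, T. Wolff. A central limit theorem for the effective conductance: linear boundary data and small ellipticity contrasts. *Comm. Math. Phys.* 328 (2014).

[BZ] E. Bolthausen, O. Zeitouni. Multiscale analysis of exit distributions for random walks in random environments. *Probab. Theory Related Fields* 138 (2007).

[DG] J.-D. Deuschel, X. Guo. Quenched local central limit theorem for random walks in a time-dependent balanced random environment. *Probab. Theory Related Fields* 182 (2022).

[DGO] M. Duerinckx, A. Gloria, F. Otto. The structure of fluctuations in stochastic homogenization. *Comm. Math. Phys.* 377 (2020).

[DL] B. Derrida, J. M. Luck. Diffusion on a random lattice: weak-disorder expansion in arbitrary dimension. *Phys. Rev. B* 28 (1983).

[EKY] L. Erdős, A. Knowles, H.-T. Yau. Averaging fluctuations in resolvents of random band matrices. *Ann. Henri Poincaré* 14 (2013).

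[F1] B. Fehrman. On the existence of an invariant measure for isotropic diffusions in random environment. *Probab. Theory Related Fields* 168 (2017).

[F2] B. Fehrman. On the exit time and stochastic homogenization of isotropic diffusions in large domains. *Ann. Inst. H. Poincaré Probab. Statist.* 55 (2019).

[Fi] D. S. Fisher. Random walks in random environments. *Phys. Rev. A* 30 (1984).

[GM] Y. Gu, J.-C. Mourrat. Scaling limit of fluctuations in stochastic homogenization. *Multiscale Model. Simul.* 14 (2016).

[GO] A. Gloria, F. Otto. An optimal variance estimate in stochastic homogenization of discrete elliptic equations. *Ann. Probab.* 39 (2011).

[IL] H. Ishii, P.-L. Lions. Viscosity solutions of fully nonlinear second-order elliptic partial differential equations. *J. Differential Equations* 83 (1990).

[O1] OpenAI. A directional zero–one law for finite-range-dependent random environments. Preprint, github.com/openai/math (2026).

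[O2] OpenAI. Directional transience implies ballisticity. Preprint, github.com/openai/math (2026).

[SZ] A.-S. Sznitman, O. Zeitouni. An invariance principle for isotropic diffusions in random environment. *Invent. Math.* 164 (2006).
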